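\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\flow}{flow}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
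\newcommand{\sR}{\mathsf R}
\newcommand{\al}{\alpha}
\newcommand{\GK}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\begin{document}
\title{Universal level dynamics of quotient quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum graph with a finite symmetry group splits into quotient graphs, one for each irreducible representation. When the classical dynamics is chaotic, the quotient spectra are expected to respond to a perturbation as the spectra of random matrices do, whether the perturbation keeps the symmetries or breaks them. We prove this for phase perturbations of deterministic graphs with rationally independent edge lengths. The main assumption is that the scattering amplitudes are at most a fixed power of $\gamma/\log N$, where $\gamma$ is the classical spectral gap and $N$ is the number of edge orbits.

The joint law of the perturbed spectra converges to that of a circular ensemble with Gaussian perturbations, whose covariance is given by a classical Green--Kubo formula. Applications include parametric universality in the sense of Simons and Altshuler, the orthogonal-to-unitary crossover in Bloch bands, and the crossovers caused by breaking the group symmetry.
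\end{abstract}
\maketitle

\section{Introduction}

Dyson \cite{Dy} showed that each irreducible representation of the symmetry group of a time-reversal invariant system singles out one of three matrix ensembles. Bohigas, Giannoni and Schmit \cite{BGS} conjectured that an individual system with chaotic classical dynamics has the spectral statistics of its ensemble. Quantum graphs have been a main testing ground for this since the work of Kottos and Smilansky \cite{KS}. On a symmetric graph, the part of the spectrum belonging to a representation is the spectrum of a quotient graph, for which Band, Berkolaiko, Joyner and Liu \cite{BBJL} gave an explicit formula. The statistics of such subspectra were studied semiclassically in \cite{KR,JMS1}. Joyner, M\"uller and Sieber \cite{JMS2} predicted symplectic statistics for a quotient by the quaternion group.

The random matrix conjecture concerns more than a single spectrum. When a parameter is varied, the whole family of spectra should behave like a pencil of random matrices \cite{SA}. Weakly breaking time reversal should produce the crossover of Pandey and Mehta \cite{PM}, and weakly breaking the group symmetry should couple the quotients by Gaussian matrices \cite{GW}. The scale of these effects should be set by a classical quantity \cite{BGOS}, which for a change of boundary phase is the conductance \cite{ET}.

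The closest earlier work on individual graphs is by Gnutzmann and Altland \cite{GA}. They derived the two-point function, including the orthogonal-to-unitary crossover, from a supersymmetric integral; see also \cite{PW}. These derivations rest on a saddle point approximation without rigorous error bounds. Maltsev and Osman \cite{MO} proved mesoscopic results for ensembles of random quantum graphs. Microscopic universality is now known for the adjacency matrices of random regular graphs \cite{BH,HHW,OA}, where the randomness of the graph is essential.

The main result of this work, Theorem~\ref{thm:graph}, establishes the predictions of the second paragraph jointly, for a class of deterministic graphs. The only average is over the wave number. The group must act freely and the scattering amplitudes must be polylogarithmically small, so graphs of bounded degree and Kirchhoff conditions are not covered. Here are two explicit instances.

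\begin{example}\label{ex:Q8}
Take a connected normal cover of $K_5$ with the quaternion group $Q_8$ as deck group. Replace each vertex by $2^r$ copies and each edge by a complete bipartite graph. Use the Sylvester--Hadamard scattering matrix at every vertex, and give the $N=10\cdot4^r$ edge orbits the lengths $\sqrt2,\sqrt3,\sqrt5,\dots$. This defines a self-adjoint Laplacian. As $r\to\infty$, its five quotient spectra become four GOE processes and one GSE process, all independent. Now add phases of size $N^{-1/2}$ to the edges, without regard to the symmetry. The five spectra then interact as the blocks of a circular ensemble do under a Gaussian perturbation.
\end{example}

\begin{example}\label{ex:Bloch}
Apply the same construction to a connected $\mathbb Z$-cover of $K_5$. The result is a periodic graph, and its quotients are the Bloch operators. Let $\mathsf g$ be the classical conductance of a period. Consider the eigenvalues at quasi-momentum $x/\sqrt{\mathsf g}$ for finitely many values of $x$. They have the same joint limit as the eigenphases of $e^{xA/n}S$, where $S$ is an $n\times n$ matrix from the circular orthogonal ensemble and $A$ is a real antisymmetric standard Gaussian matrix.
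\end{example}

The proof cuts all edges open and closes them one orbit at a time, in random order. Each step is the composition of scattering matrices of \cite{KSch}, whose action on Haar measure was studied by Neretin \cite{Ne}. We show that the perturbation stays linear along this process, and that the reduced scattering matrix becomes exactly invariant. Several ingredients come from elsewhere. The passage from wave numbers to independent phases is that of \cite{BG}. Reaching eigenvalue statistics through Gaussian wave amplitudes follows the spirit of \cite{BS,HHW}, although our proof of Gaussianity is different. Related martingales occur in recent work on Anderson delocalization; see \cite{Sa} and the references there.

Section~\ref{sec:def} states the main theorem and reduces it to a theorem on block unitary matrices. Section~\ref{sec:close} introduces the closing process, Section~\ref{sec:stab} follows the perturbation along it, and Section~\ref{sec:law} identifies the limit. Applications are collected in Section~\ref{sec:app}. Two longer proofs are placed in Appendices~\ref{app:flat} and~\ref{app:gauss}.

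\section{Perturbed quotients -- definitions and main results}\label{sec:def}

Throughout, $G$ is a fixed finite group. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms and $\|\cdot\|$ for the operator norm.

\subsection{Symmetric graphs and their spectral flow}

\begin{defn}\label{def:graph}
Let $G$ act on a finite graph $\Gamma$, freely on the vertices, so that $\Gamma/G$ is a simple graph with $N$ edges. Give the edges $G$-invariant lengths $\ell$ whose $N$ values are rationally independent. Let $\sJ$ be the reversal of directed edges. Let $\Sigma=\bigoplus_v\Sigma_v$ commute with $G$, where $\Sigma_v$ is a symmetric unitary matrix indexed by the edges leaving $v$. For a real function $\varphi$ on the directed edges, put
\[
U(k,\varphi)=e^{i(k\ell+\varphi)}\Sigma\sJ .
\]
The spectrum of the graph perturbed by $\varphi$ consists of the zeros $k>0$ of $\det(1-U(k,\varphi))$.
\end{defn}

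If $\Sigma$ is real and $\varphi=0$, the numbers $k^2$ are the positive eigenvalues of the Laplacian with vertex conditions $(1-\Sigma_v)f=(1+\Sigma_v)f'=0$. The part of $\varphi$ that is odd under $\sJ$ is a magnetic potential, and the even part acts as a small change of lengths. If $\varphi$ is $G$-invariant, then $U$ acts on the intertwiners from an irreducible representation $\rho$. This action is the evolution operator of the quotient graph $\Gamma_\rho$ \cite[Sec.~4.4]{BBJL}.

For a unitary $U$ with eigenphases $\theta_j\in(0,2\pi)$ and a Hermitian $X$, define
\begin{gather*}
\cN(U)=-\frac1\pi\Im\tr\log(1-U)=\frac1{2\pi}\sum_j(\pi-\theta_j),\\
\flow(X,U)=\frac{\tr X}{2\pi}+\cN(e^{iX}U)-\cN(U).
\end{gather*}
The flow is the signed number of eigenvalues of $e^{iuX}U$ that pass through $1$ as $u$ goes from $0$ to $1$. Thus $\flow(\varphi+y\ell,U(k,0))-\flow(\varphi,U(k,0))$ counts the perturbed spectrum in $(k,k+y)$. The flows record both the positions and the labels of the perturbed levels. For invariant $\varphi$, the flow of $\Gamma_\rho$ is $\flow(p_\rho\varphi,U(k,0))/\deg\rho$, where $p_\rho$ is the isotypic projection.

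The classical dynamics is the doubly stochastic matrix $\sM=(|(\Sigma\sJ)_{ee'}|^2)$. We call $\gamma\in(0,\frac12]$ a \emph{gap} if $|(1-\sM)f|\ge\gamma|f|$ for all $f$ of mean zero. Let $\sR$ invert $1-\sM$ on such functions and vanish on constants. The \emph{Green--Kubo form} is
\[
\GK\varphi\psi=\langle\sR\varphi,\sR\psi\rangle-\langle\sM\sR\varphi,\sM\sR\psi\rangle .
\]
On functions of mean zero its matrix is $\sR+\sR^T-1$, the sum of the classical correlations over all times. The form is invariant under $G$, and also under $\sJ$ because $\sM^T=\sJ\sM\sJ$.

\subsection{The matrix model and the main theorem}

Let $I$ be a finite set with an action of $G$ and a commuting involution $\al\mapsto\bar\al$. We consider families $(\varphi_\al)_{\al\in I}$ with $\varphi_{g\al}=g\varphi_\al$ and $\varphi_{\bar\al}=\sJ\varphi_\al$. Every finite family can be enlarged to one of this kind.

\begin{defn}[Matrix model]\label{def:model}
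Let $\mathsf m\in\mathbb R^I$ and let $\mathsf c$ be a covariance matrix on $\mathbb R^I$, both invariant under $G$ and the involution. For even $n$, let $A$ be Haar distributed among the unitary operators on $\C[G]\otimes\C^n$ that commute with $G$. For $j<j'$ and $h\in G$, take independent centred Gaussian vectors $\xi=\xi^{jj'h}\in\mathbb R^I$ with covariance $\mathsf c$. Let $X_\al$ be the Hermitian matrix with diagonal blocks $\mathsf m_\al/(n|G|)$ and entries
\[
(X_\al)_{(g,j),(gh,j')}=\frac{(1+i)\,\xi_{g^{-1}\al}+(1-i)\,\xi_{g^{-1}\bar\al}}{2n|G|},\qquad j<j'.
\]
The matrix model is the family $e^{iX_\al}A^TA$.
\end{defn}

The quotients of $A$ are independent Haar unitary matrices. Transposition pairs $\rho$ with $\bar\rho$, by a symmetric form for real $\rho$ and an alternating form for quaternionic $\rho$. So the quotients of $A^TA$ belong to the circular orthogonal, unitary or symplectic ensemble when $\rho$ is real, complex or quaternionic. They are independent, except that $\rho$ and $\bar\rho$ have the same spectrum.

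\begin{thm}[Universality of the level dynamics]\label{thm:graph}
There is a constant $C_G$ with the following property. Take a sequence of graphs as in Definition~\ref{def:graph} with $N\to\infty$, gaps $\gamma$ and families $(\varphi_\al)_{\al\in I}$. Put $\Lambda=\gamma^{-1}\log N$ and assume that
\begin{gather*}
\max|\Sigma_{ee'}|\le\Lambda^{-C_G},\qquad \max|\varphi_\al(e)|\le\Lambda^{-C_G},\qquad|\varphi_\al|\le\Lambda,\\
\sum_e\varphi_\al(e)\to\mathsf m_\al,\qquad \GK{\varphi_\al}{\varphi_{\al'}}\to\mathsf c_{\al\al'} .
\end{gather*}
Let $k$ be uniform on $[0,k_{\max}]$. As first $k_{\max}\to\infty$ and then $N\to\infty$, the joint law of
\[
\flow(\varphi_\al,U(k,0))\quad(\al\in I),\qquad \flow(p_\rho\varphi_\al,U(k,0))\quad(\al\text{ fixed by }G,\ \text{all }\rho)
\]
converges. Its limit equals the limit, as $n\to\infty$, of the joint law of $\flow(X_\al,A^TA)$ and $\flow(p_\rho X_\al,A^TA)$ in the matrix model.
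\end{thm}

\subsection{Block unitary matrices}

Let $G$ act on $V=\C^b$ by real orthogonal matrices. Let $\cA\subset\End V$ be their span, and let $\varpi$ be the orthogonal projection of $\End V$ onto $\cA$. Constants $C,c>0$ may depend on $G$ and $V$.

Let $K$ be a finite set, whose elements we call \emph{ports}. Matrices on $V^K$ are written in $b\times b$ blocks, and we put $\diag W=(W_{kk})_{k\in K}$ and $\delta(W)=\max\|W_{ij}\|$. Let $\cU_K$ be the group of unitary matrices commuting with $G$, let $\cO_K$ be its real elements and $\cU'_K$ its commutator subgroup. The symmetric elements of $\cU_K$ form a set $\cS_K$. The group $\cU_K$ acts on $\cS_K$ by the congruences $W\mapsto AWA^T$, and the action is transitive because $W$ has a square root in $\cS_K$. Let $\mu_K$ be the invariant probability measure. A subscript $s$ in place of $K$ refers to a set of $s$ ports.

For $W\in\cS_K$ define the contraction $M$ on $(\End V)^K$ by
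\[
(Mf)_i=\sum_jW_{ij}f_jW_{ij}^* .
\]
Both $M$ and $M^*$ fix the constant functions with values in $\cA$. Let $\Pi$ be the orthogonal projection onto these, and put $P=1-\Pi$ and $\nu(W)=\|M-\Pi\|$. When it exists, $R$ denotes the inverse of $1-M$ on $\ran P$, extended by zero.

\begin{defn}\label{def:adm}
Consider a sequence of matrices $S\in\cS_K$ and unitary matrices $S_\al=S+\Delta_\al$, $\al\in I$, with $N=|K|\to\infty$. It is \emph{admissible} if the following hold for some $\gamma\in(0,1]$ and $\delta\le\Lambda^{-C_*}$, where $\Lambda=\gamma^{-1}\log N$ and $C_*$ is fixed in Section~\ref{sec:close}.
\begin{enumerate}
\item[(A1)] $\delta(S)\le\delta$, and $|(1-M)f|\ge\gamma|f|$ for $f\in\ran P$.
\item[(A2)] $\|\Delta_\al\|$, $|\diag\Delta_\al|$ and $|P\diag(\Delta_\al S^*)|$ are at most $\delta$.
\item[(A3)] $S_\al^T=Q_\al S_{\bar\al}Q_\al^{-1}$, with $Q_\al$ block diagonal, unitary and $\|Q_\al-1\|\to0$.
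\item[(A4)] $\tr(g\Delta_\al S^*)$ and $\tr(\Delta_\al^*g\Delta_{\al'}h)$ converge for all $g,h\in G$.
\end{enumerate}
The limits in (A4) are the \emph{data} of the sequence.
\end{defn}

\begin{thm}\label{thm:matrix}
Let $D=\bigoplus_kz_k1_V$, with the $z_k$ independent and uniform on the unit circle. For an admissible sequence, the law of $(\cN(DS_\al)-\cN(DS))_{\al\in I}$ converges. For given $V$ and $I$, the limit depends only on the data.
\end{thm}

The proof is completed in Section~\ref{sec:end}. We first deduce the main theorem.

\subsection{Proof of Theorem \ref{thm:graph}}

The flows are bounded functions of the $N$ phases $e^{ik\ell}$, continuous off a closed null set. By Weyl's equidistribution theorem we may replace these phases by independent uniform $z_k$.

The ports are the edge orbits, so $V=\C[G]\otimes\C^2$. Let $Q$ be the symmetric square root of $\sJ$ with eigenvalues $1$ and $i$. Then $S=Q\Sigma Q=Q(\Sigma\sJ)Q^{-1}$ lies in $\cS_K$. Since $Q$ acts in the same way on every port and commutes with $G$, we may check (A1) for $\Sigma\sJ$.

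An element of $(\End V)^K$ is a function on the pairs of directed edges $(e,ge)$ and $(e,g\sJ e)$. The action is free and $\Gamma/G$ has no loops, so $M$ acts on the pairs $(e,ge)$ with fixed $g$ as $\sM$ does. The constants in these $|G|$ copies of $\sM$ span $\ran\Pi$. As $\Gamma/G$ has no multiple edges, a pair $(e,g\sJ e)$ is reached only from $(\sJ e,ge)$, with a weight of modulus at most $\max|\Sigma_{ee'}|^2$. This proves (A1).

Let $X=Q\varphi_\al Q^{-1}$ and $F=-RX$, and choose the gauge
\[
S_\al=e^{i(X+F)}Se^{-iF}.
\]
This is the martingale--coboundary decomposition of \cite{Go}. The matrices $X$, $F$ and $MF$ are conjugates by $Q$ of real diagonal matrices, so they commute. Hence $DS_\al$ is conjugate to $De^{iX}S$. Since $X^T=Q\varphi_{\bar\al}Q^{-1}$, condition (A3) holds if $\|F\|\to0$.

Put $\varepsilon=\Lambda^{-C_G}$. Each block row of $M$ has norm at most $C\varepsilon$, and $R=P+MR$. So $|F|\le\Lambda^2$ and $\|F\|\le C\varepsilon\Lambda^2$. Using $X+F=\Pi X+MF$, we get
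\[
\Delta_\al S^*=i(\Pi X+MF-SFS^*)+O(\varepsilon\Lambda^4)
\]
in Hilbert--Schmidt norm. Since $\diag(SFS^*)=MF$, this gives the last bound in (A2) with $C_G=C_*+7$. The other two follow from $\|F\|\le C\varepsilon\Lambda^2$ and $\delta(S)\le C\varepsilon$.

The same formula gives the second limit in
\begin{equation}\label{eq:data}
\tr(g\Delta_\al S^*)\to1_{g=1}\bigl(i\mathsf m_\al-\tfrac12\mathsf c_{\al\al}\bigr),\qquad
\tr(\Delta_\al^*g\Delta_{\al'}h)\to1_{gh=1}\,\mathsf c_{\al,g\al'},
\end{equation}
because $|\Pi X|\to0$ and the action is free. For the first limit, expand $e^{i(X+F)}e^{-iSFS^*}$ to second order. The error has trace norm $O(\varepsilon\Lambda^6)$, and the commutator term contributes a multiple of $\tr(g[X+F,MF])=0$. The sequence is therefore admissible.

For the matrix model take $S=AA^T$ and $S_\al=Ae^{iX_\al}A^T$. The factor $D$ can be absorbed into $A$, and $S_\al$ is conjugate to $e^{iX_\al}A^TA$. We have $S_\al^T=S_{\bar\al}$. In probability, $\|X_\al\|=O(n^{-1/2})$, and \eqref{eq:data} holds by the law of large numbers.

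Under conjugation or congruence by $\cU_K$, every nontrivial irreducible subspace of matrices has dimension at least $cn^2$. Under conjugation the invariant matrices form $\cA$, and under congruence there are none. Schur orthogonality therefore shows that the two diagonals in (A2) have mean square $O(1/n)$. Finally, apply Propositions~\ref{prop:flat}(b) and~\ref{prop:inv} to the sequence of graphs. They show that a matrix with law $\mu_s$ has $\delta(W),\nu(W)\le s^{-1/2}\log^qs$ with probability tending to one. So the model satisfies Definition~\ref{def:adm} with $\gamma=\frac12$ and $\delta=n^{-1/3}$, with probability tending to one.

To include the flows of the quotients, enlarge both families by the matrices $S+p_\rho\Delta_\al$, for $\al$ fixed by $G$. Admissibility is preserved, and the new data are linear combinations of the old. Theorem~\ref{thm:matrix} now gives the result. \qed

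\section{Closing the ports}\label{sec:close}

Let $W$ be unitary on $V^K$, let $l\in K$ and $|z|=1$. Write $\hat l=K\setminus\{l\}$, and let $e_l:V\to V^K$ be the inclusion. For all but finitely many $z$ we can define
\[
Z=(\bar z-W_{ll})^{-1},\quad L=\begin{pmatrix}1&W_{\hat ll}Z\end{pmatrix},\quad
\check L=\begin{pmatrix}1\\ ZW_{l\hat l}\end{pmatrix},\quad
W'=W_{\hat l\hat l}+W_{\hat ll}ZW_{l\hat l}.
\]
We say that $W'$ results from \emph{closing} $l$. It describes the waves whose output at $l$ is fed back with phase $z$. For such a wave, $\check L$ recovers the full input from the input on $\hat l$, and $L^*$ does the same for the output. So $W'$ is unitary and
\begin{equation}\label{eq:lift}
W\check L=L^*W'.
\end{equation}
Multiplying out gives
\begin{gather}
L^*L=1+B+B^*,\quad B=We_lZe_l^*;\qquad \check L\check L^*=1+\check B+\check B^*,\quad\check B=e_lZe_l^*W;\label{eq:LL}\\
W_1'-W_2'=L_1(W_1-W_2)\check L_2,\label{eq:diff}
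\end{gather}
where $W_1$ and $W_2$ are closed with the same $l$ and $z$. The Schur formula for $\det(1-uDW)$, continued from $u=0$ to $u=1$, gives
\begin{equation}\label{eq:N}
\cN(DW)=\cN(D_{\hat l}W')-\tfrac1\pi\Im\tr\log(1-zW_{ll}).
\end{equation}
If $W\in\cS_K$, then $W'\in\cS_{\hat l}$ and $\check L=L^T$. If $\|W_{ll}\|<1$, then $Z=\sum_{j\ge0}z^{j+1}W_{ll}^j$. Consequently \emph{a product containing factors $Z$ but no factor $Z^*$ has mean zero in $z$}, and so does its adjoint.

Given an admissible sequence, close the ports in a uniformly random order, using the phases $z_k$. Let $K_s$ be the set of open ports when $s$ remain, and let $W_s$ and $W_{\al,s}$ be the matrices obtained from $S$ and $S_\al$. They are Schur complements, so they depend on $K_s$ but not otherwise on the order. Put $\Delta_{\al,s}=W_{\al,s}-W_s$, and define its linearization by
\[
Y_{\al,N}=\Delta_\al,\qquad Y_{\al,s-1}=LY_{\al,s}\check L,
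\]
where $L$ and $\check L$ belong to $W_s$. In one-step computations we drop $s$ and mark the next value by a prime. The symbol $\E_s$ is the conditional mean over the next port $l$ and its phase $z$.

Call a matrix of the same form as $D$ a \emph{phase matrix}. Replacing $S$ and $S_\al$ by $\Omega S\Omega$ and $\Omega S_\al\Omega$, for an independent uniform phase matrix $\Omega$, changes neither the hypotheses nor the conclusion of Theorem~\ref{thm:matrix}. We do this once and for all. The law of the matrices at each size is then invariant under congruence by phase matrices.

Fix a large constant $C_0\ge1000$, depending on $b$, and put
\[
C_*=5C_0,\qquad s_*=\Lambda^{C_0},\qquad \sigma=\sigma_s=\min(s,s_*),\qquad N_1=\lfloor N/\Lambda^5\rfloor .
\]
Unitarity forces $N\ge\delta^{-2}\ge s_*^{10}$.

\begin{prop}[Flatness]\label{prop:flat}
There is $q=q(b)$ such that the following holds. Fix $H$, let $t$ be large in terms of $H$, and let $N$ be large in terms of $t$. Outside an event of probability $Ce^{-c\log^2t}$, every $s\ge t$ satisfies:
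\begin{enumerate}
\item[(a)] $\delta(W_s)\le\sigma^{-2/5}$, and $\nu(W_s)\le\frac12$ if $s\le N_1$;
\item[(b)] $\delta(W_s),\,\nu(W_s)\le s^{-1/2}\log^qs$ if $s\le s_*$;
\item[(c)] $\delta(W_{\al,s})\le\sigma^{-2/5}$ if $|\Delta_{\al,r}|\le H$ for all $r>s$.
\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app:flat}. From here on, constants may also depend on $I$ and on the data.

\section{Stability of the perturbation}\label{sec:stab}

Let $W_1,W_2$ be unitary and let $Y$ be any matrix on $V^{K_s}$. Put
\[
a=\diag(YW_2^*),\quad \tau=\sum_k\varpi(a_k),\quad d=\diag Y,\quad\tilde d=\diag(W_1^*YW_2^*).
\]
For $\kappa\in\{\frac14,\frac1{16}\}$ define
\[
\cV_\kappa(Y)=|Y|^2+|\tau|^2+w\bigl(|Pa|^2+|d|^2+|\tilde d|^2\bigr),\qquad w=\sigma^\kappa\max(1,s/N_1).
\]
For $Y_\al$ we take $W_1=W_2=W$. For a difference $W_1-W_2$ we take the two matrices themselves, and then $\tilde d=-d^*$.

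\begin{lem}\label{lem:lyap}
Suppose that $W\in\cS_{K_s}$ satisfies Proposition~\ref{prop:flat}(a), that $\sigma$ is large, and that
\[
\delta(W_j)\le\sigma^{-2/5},\qquad|W_j-W|\le H,\qquad\|W_j-W\|\le\sigma^{-1/100}\qquad(j=1,2).
\]
Let $Y'=L_1Y\check L_2$ and $\cV=\cV_\kappa(Y)$. Then
\begin{gather}
\E_s\cV_\kappa(Y')\le(1+C_H\sigma^{-1/50}/s)\,\cV,\label{eq:lyap}\\
|\E_s\tau'-\tau|\le C_H\sigma^{-1/50}\cV^{1/2}/s,\qquad\E_s|\tau'-\tau|^2\le C_H\sigma^{-1/50}\cV/s.\label{eq:tau}
\end{gather}
\end{lem}

\begin{proof}
Put $\eta=\sigma^{-2/5}$ and $A=YW_2^*$. We have $w\eta^2\le\sigma^{-1/2}$. Since $w\le s$, we also have $|a|^2=|Pa|^2+|\tau|^2/s\le\cV/w$.

\emph{The norm.} By \eqref{eq:LL},
\begin{equation}\label{eq:normY}
|Y'|^2=\tr\bigl(Y^*(1+B_1+B_1^*)Y(1+\check B_2+\check B_2^*)\bigr).
\end{equation}
After averaging over $z$, only $|Y|^2$ and $2\Re\tr((Y^*W_1)_{ll}Z_1a_lZ_2^*)$ contribute. Hence
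\begin{equation}\label{eq:drift}
\bigl|\E_s|Y'|^2-|Y|^2\bigr|\le C|Y||a|/s\le Cw^{-1/2}\cV/s .
\end{equation}

\emph{The diagonals.} By \eqref{eq:lift},
\[
A'=L_1AL_2^*,\qquad (W_1^*YW_2^*)'=\check L_1^*(W_1^*YW_2^*)L_2^* .
\]
Let $\iota$ be the change of $a$, $d$ or $\tilde d$ on the remaining ports. Its norm is at most $C\eta$ times the norm of the $l$-th row and column of the corresponding matrix. So $\E_s|\iota|^2\le C\eta^2|Y|^2/s$. For $d$ and $\tilde d$ the change has mean zero in $z$, so their terms in $\cV$ grow on average by at most $Cw\eta^2\cV/s$.

For $a$, we have $s\,\E_s\iota=M_{12}a+O(\eta^2|a|)$, where $M_{12}f=\diag(W_1fW_2^*)$. Summing the squares of the blocks gives $\|M_{12}-M\|\le C\eta H$. The new projection annihilates the constant $\Pi a$, so
\[
\E_s|P'a'|^2\le\E_s|(Pa)_{\hat l}+\iota|^2\le\Bigl(1+\frac{2\nu(W)-1}s\Bigr)|Pa|^2+\frac{C_H\eta|a|^2+C\eta^2|Y|^2}s .
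\]
For $s\le N_1$ the first factor is at most $1$. For $s>N_1$ it is at most $1+1/s$, which is cancelled by $w'/w=1-1/s$. After multiplication by $w$, the last term is $O_H(\sigma^{-2/5}\cV/s)$.

\emph{The trace.} Write $L_j=L+\epsilon_je_l^*$, so that $|\epsilon_j|\le C|(W_j-W)e_l|$. The matrix $\epsilon_j$ contains only positive powers of $z$. Each $g\in G$ commutes with $L$, so
\[
\tr(gA')-\tr(gA)=\tr\bigl(Ag(B+B^*)\bigr)+\tr(e_l^*AL^*g\epsilon_1)+\tr(\epsilon_2^*gLAe_l)+\tr(a_l\epsilon_2^*g\epsilon_1).
\]
Let $r_l=|Ae_l|+|e_l^*A|$ and $h_l=\max_j|(W_j-W)e_l|$. The right side is at most $C(|d_l|+|\tilde d_l|+r_lh_l)$ in modulus. In its mean over $z$, the first term vanishes and only the $l$-th column of $L$ contributes to the next two. So that mean is $O(|a_l|h_l)$. Now use $h_l\le C\sigma^{-1/100}$ and $\sum h_l^2\le2H^2$. This proves \eqref{eq:tau}, and adding the estimates gives \eqref{eq:lyap}.
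\end{proof}

\begin{prop}\label{prop:stab}
For every $\varepsilon>0$ there are $H$ and $t$ such that the following holds for large $N$, with probability at least $1-\varepsilon$. For all $s\ge t$ and $\al\in I$, the conclusions of Proposition~\ref{prop:flat} hold, and
\begin{equation}\label{eq:boot}
\begin{gathered}
\cV_{1/4}(\Delta_\al),\ \cV_{1/4}(Y_\al)\le H^2,\qquad\|\Delta_\al\|\le\sigma^{-1/100},\\
|\Delta_\al-Y_\al|,\ |Y_\al+WY_\al^*W|\le\sigma^{-1/40}.
\end{gathered}
\end{equation}
Moreover, as $N\to\infty$ and then $t\to\infty$, the following hold in probability.
\begin{enumerate}
\item[(i)] The traces in \textup{(A4)}, computed with $W_t$ and with either $\Delta_{\al,t}$ or $Y_{\al,t}$, tend to the data.
\item[(ii)] $\cN(DS_\al)-\cN(DS)-\cN(D_{K_t}W_{\al,t})+\cN(D_{K_t}W_t)\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
We omit $\al$. Unitarity gives $\Delta+W\Delta^*W=-\Delta\Delta^*W$. So $\|\Delta\|^2\le|\Delta+W\Delta^*W|$, and the bound on $\|\Delta\|$ follows from the second line of \eqref{eq:boot}. The same identity, with (A2) and (A4), shows that at $s=N$ both values of $\cV_{1/4}$ are $O(1)$, and that $|Y+WY^*W|=O(\delta)$.

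Stop the process when a conclusion of Proposition~\ref{prop:flat} or a bound in \eqref{eq:boot} first fails. Until then Lemma~\ref{lem:lyap} applies to $Y$ and, by \eqref{eq:diff}, to $\Delta$. The sum $\sum_{s>t}\sigma^{-1/50}/s$ tends to zero as $N\to\infty$ and then $t\to\infty$. By the maximal inequality for nonnegative supermartingales, the bounds on $\cV_{1/4}$ fail with probability at most $C/H^2$, once $t$ is large in terms of $H$.

Before stopping, $|a|\le H\sigma^{-1/8}$ for both $Y$ and $\Delta$. Since $\Delta\Delta^*=-\Delta W^*-W\Delta^*$, this implies
\begin{equation}\label{eq:rows}
|e_l^*\Delta|\le C_H\sigma^{-1/16}.
\end{equation}
The error $E=\Delta-Y$ satisfies $E'=LE\check L+\epsilon_1e_l^*\Delta\check L$. The last term has mean zero in $z$ and norm at most $C_H\sigma^{-1/16}|\Delta e_l|$. The part of $LE\check L$ that depends on $z$ has norm at most $C(|Ee_l|+|e_l^*E|)$. With \eqref{eq:drift}, this gives
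\[
\E_s|E'|^2\le|E|^2+C_H\sigma^{-1/16}/s .
\]
By \eqref{eq:lift}, the matrix $Y+WY^*W$ evolves by the same linear rule as $Y$, and its vector $a$ is $a+a^*$. So it obeys the same inequality. The total drift down to size $s$ is at most $C_H\sigma_s^{-1/18}$. Apply the maximal inequality on each dyadic range of $\sigma$. The second line of \eqref{eq:boot} then fails with probability at most $C_Ht^{1/20-1/18}$. Choosing first $H$ and then $t$ proves \eqref{eq:boot}.

The linear traces in (i) converge by \eqref{eq:tau}. For the quadratic ones, let $Y$ be a fixed linear combination of the matrices $gY_\al h$. It evolves linearly, with $|a|\le C_H\sigma^{-1/8}$ and $\|Y\|\le C\sigma^{-1/100}$. By \eqref{eq:normY}, the increment of $|Y|^2$ is at most $C\|Y\|$ times the sum of the norms of the $l$-th rows and columns of $Y$, $W^*Y$ and $YW^*$. So it has second moment $O_H(\sigma^{-1/50}/s)$, and by \eqref{eq:drift} it has mean $O_H(\sigma^{-1/8}/s)$. Summation and polarization give (i).

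For (ii), use \eqref{eq:N}. Each step contributes a difference of two logarithms. It has mean zero and second moment at most $C|\diag\Delta|^2/s\le C_H\sigma^{-1/4}/s$.
\end{proof}

\section{The law of the reduced matrices}\label{sec:law}

Number the ports so that $K_s=\{1,\dots,s\}$, and write $z_k=\omega_k^2$ with $\omega_k$ uniform on the circle. Closing is continuous for almost all phases. By Proposition~\ref{prop:stab}, we can therefore pass to a subsequence of $N$ along which the matrices $W_s,W_{\al,s},Y_{\al,s}$ and the phases converge jointly in law for all fixed $s$. We call the result a \emph{limit system}. In it, the matrices of size $s$ are exchangeable in the ports and independent of $\omega_1,\dots,\omega_s$, and the smaller ones are obtained by closing. The bounds of Propositions~\ref{prop:flat} and~\ref{prop:stab} persist, with $\sigma_s=s$.

\subsection{Invariance}

Take $K=K_t$, $J=K_{t+m}\setminus K_t$, $W=W_{t+m}$ and $\Omega=\bigoplus_{j\in J}\omega_j1_V$. Put
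\begin{equation}\label{eq:v}
Z_J=(D_J^{-1}-W_{JJ})^{-1},\qquad v=W_{KJ}Z_J\Omega^{-1}.
\end{equation}
When $J$ is closed, $v^T$ gives the wave amplitudes on $J$ in terms of the input on $K$. These amplitudes are conditionally Gaussian in the limit. We need the following consequence, proved in Appendix~\ref{app:gauss}.

\begin{prop}\label{prop:gauss}
In a limit system, let $O\in\cO_J$. Replacing $v$ by $vO$ changes the law of $(v,W_t,(Y_{\al,t})_\al,D_K)$ by at most $Ce^{-c\log^2t}$ in total variation.
\end{prop}

\begin{prop}\label{prop:inv}
In a limit system, for $m\ge3$, the law of $(W_m,(Y_{\al,m})_\al)$ is invariant under simultaneous congruence by $\cU_m'$. The law of $W_m$ is $\mu_m$.
\end{prop}

\begin{proof}
Close $K$ instead of $J$, and apply the congruence by $\Omega$. The resulting matrices $\widetilde W,\widetilde Y_\al$ have the law of $W_m,Y_{\al,m}$. Computing the $JJ$ block of $(D^{-1}-W)^{-1}$ in two ways gives
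\[
(1-\widetilde W)^{-1}=(1-\Omega W_{JJ}\Omega)^{-1}+u\,\cG v,
\]
where $u=\Omega^{-1}Z_JW_{JK}$ and $\cG=(D_K^{-1}-W_t)^{-1}$. This identity is algebraic, so we may differentiate it in the direction $Y_{\al,t+m}$. The derivatives of $\widetilde W$ and $W_t$ are $\widetilde Y_\al$ and $Y_{\al,t}$.

Let $t\to\infty$. In probability, $W_{JJ}\to0$ and $\|Y_{\al,t+m}\|\to0$. So $u=v^T$ stays bounded, and the derivatives of $u$, $v$ and $W_{JJ}$ tend to zero. None of these depends on $D_K$. As a function of a common phase of $D_K$, a matrix element $x^*\cG y$ is the Cauchy transform of a measure of total variation at most $|x||y|$. Kolmogorov's theorem \cite[Ch.~3]{Du} gives $\E|x^*\cG y|^{1/2}\le C(|x||y|)^{1/2}$. Hence, in probability,
\[
(1-\widetilde W)^{-1}-1-v^T\cG v\to0,\qquad
(1-\widetilde W)^{-1}\widetilde Y_\al(1-\widetilde W)^{-1}-v^T\cG Y_{\al,t}\cG v\to0 .
\]
By Proposition~\ref{prop:gauss}, the law of $(\widetilde W,(\widetilde Y_\al)_\al)$ is invariant under $\cO_m$.

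It is also invariant under phase matrices. The Lie algebra of $\cU_m$ is that of $\cO_m$ plus $i\mathfrak p$, where $\mathfrak p$ consists of the real symmetric matrices commuting with $G$. The space $\mathfrak p$ is a sum, over the real irreducible representations in $V$, of spaces of Hermitian matrices over $\mathbb R$, $\C$ or $\mathbb H$. Their traceless parts are irreducible and pairwise inequivalent $\cO_m$-modules. The matrix $1_V\oplus(-1_V)\oplus0$ lies in their sum and has a nonzero component in each. So the group generated by $\cO_m$ and the phase matrices contains $\cU_m'$.

It remains to treat the torus $\cU_m/\cU_m'$. Let $\chi(A)=\prod_\rho(\det A_\rho)^{n_\rho}$ be a nontrivial character, where $A_\rho$ is the quotient of $A$. Let $f_m\ne0$ be a function on $\cS_m$ with $f_m(AWA^T)=\chi(A)f_m(W)$. It suffices to show that $\E f_m(W_m)=0$. Note that $n_\rho=n_{\bar\rho}$, because $\chi$ is trivial on $\cO_m$.

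For $s>m$, let $f_s(W)$ be the mean of $f_{s-1}((AWA^T)')$ over $A\in\cU_s'$ and $z$. Then $\E f_s(W_s)=\E f_m(W_m)$. Since $\cU_s=\cU_{s-1}\cU_s'$, the function $f_s$ has the same equivariance. Hence $|f_s|$ is a constant $c_s$, and $f_s^2$ is a multiple of $\chi$.

Let $r=W_{ll}$. In each quotient, the Schur formula for $\det(W-\bar ze_le_l^*)$ gives
\[
\det W'=\det W\,\det(-z)\,\overline{\det(1-zr)}\big/\det(1-zr).
\]
So, if $c_{s-1}\ne0$, the unimodular function $F(z)=f_{s-1}(W')/c_{s-1}$ satisfies
\[
F^2=\mathrm{const}\cdot z^j\exp\bigl(2i\Im(z\lambda)+O(|r|^2)\bigr),\qquad\lambda=\sum_\rho n_\rho\tr r_\rho,
\]
for some integer $j$. Therefore
\[
|\E_zF|^2=1-\Var F\le1-\tfrac14\Var F^2\le1-c|\lambda|^2+C|r|^4 .
\]
On a $\cU_s'$-orbit, the variables $\tr r_\rho=\tr r_{\bar\rho}$ are centred, and they are independent for distinct pairs $\{\rho,\bar\rho\}$. The moduli $|\tr r_\rho|$ and $|r_\rho|$ are distributed as in the circular ensembles. So $\E|\lambda|^2\ge c/s$ and $\E|r|^4\le C/s^2$. It follows that $c_s\le(1-c/s)c_{s-1}$ for large $s$, and $c_s\to0$.
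\end{proof}

\subsection{Identification of the law}

\begin{prop}\label{prop:ident}
In a limit system, the law of $(W_t,(Y_{\al,t})_\al)$ is determined by the data.
\end{prop}

\begin{proof}
Take $T>2t$, $W=W_T$ and $X_\al=W^{-1/2}Y_{\al,T}W^{-1/2}$. For $O\in\cO_T\cap\cU_T'$, congruence by $W^{1/2}OW^{-1/2}$ fixes $W$ and sends $X_\al$ to $OX_\al O^T$. By Proposition~\ref{prop:inv}, we may apply it with an independent Haar $O$ without changing the law.

We have $Y_{\al,t}=\Phi^TX_\al\Phi$, where $\Phi=W^{1/2}L^T$ and $L$ is the product of the closing matrices from size $T$ to size $t$. Put $\Psi=(\Re\Phi,\Im\Phi)$. Then $O^T\Psi$ has the law of $\Psi_0(\Psi^T\Psi)^{1/2}$, where $\Psi_0:V^{2t}\to V^T$ is an independent uniform real $G$-equivariant isometry. So $Y_{\al,t}$ is a continuous function of $\Psi^T\Psi/T$ and $T\Psi_0^TX_\al\Psi_0$.

The pair $(W_t,\Psi^T\Psi/T)$ is a function of $W$ and the phases, so its law is the same in all limit systems. It is tight as $T\to\infty$, since $\E|L|^2=bT$ by \eqref{eq:LL}. It remains to show that, conditionally on $W$ and the $X_\al$, the matrices $T\Psi_0^TX_\al\Psi_0$ have a limit law determined by the data.

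Write $\Psi_0=y(y^Ty)^{-1/2}$, where $y=|G|^{-1}\sum_ggy_0g^{-1}$ and $y_0$ is a real standard Gaussian matrix. Then $y^Ty/T$ tends to a fixed invertible matrix. The entries of $y^TX_\al y$ are Gaussian quadratic forms. By \eqref{eq:boot}, $|X_\al|$ is bounded and $\|X_\al\|\to0$ in probability, so their cumulants of order at least three tend to zero.

Their means and covariances are fixed linear combinations of the traces $\tr(gX_\al)$ and $\tr(XgX'h)$. Here $X$ and $X'$ range over the $X_\al$ and their adjoints, transposes and conjugates. By \eqref{eq:boot}, $|X_\al^*+X_\al|\to0$. Closing commutes with block diagonal conjugation, so (A3) gives $W_{\al,T}^T=W_{\bar\al,T}$ in the limit system. Hence $|X_\al^T-X_{\bar\al}|\to0$. By Proposition~\ref{prop:stab}(i), all these traces converge to values determined by the data.
\end{proof}

\subsection{Proof of Theorem \ref{thm:matrix}}\label{sec:end}

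By Proposition~\ref{prop:stab}(ii), the laws in the theorem are tight. Each of their limit points is the limit, as $t\to\infty$, of the law of $(\cN(D_{K_t}W_{\al,t})-\cN(D_{K_t}W_t))_\al$ in some limit system. So it suffices to compare two limit systems with the same data.

By Proposition~\ref{prop:ident}, we can couple them at size $t$ so that they share $W_t$ and all $Y_{\al,t}$. Fix $\al$, let $W_1,W_2$ be the two versions of $W_{\al,t}$, and put $Y=W_1-W_2$. We claim that $\cV_{1/16}(Y)\to0$ in probability as $t\to\infty$. On the event \eqref{eq:boot}, we have $|Y|\le2t^{-1/40}$ and $|d|=|\tilde d|\le2Ht^{-1/8}$. Write $YW_2^*=YW_t^*+Y(W_2-W_t)^*$. Then \eqref{eq:rows} gives $|Pa|\le C_Ht^{-1/16}$, and Proposition~\ref{prop:stab}(i) gives $\tau\to0$. This proves the claim.

Close the remaining ports of both systems in the same random order and with the same phases. Given $\varepsilon$, Proposition~\ref{prop:stab} provides $H$ and $s_0$, independent of $t$, such that the hypotheses of Lemma~\ref{lem:lyap} hold down to size $s_0$ with probability at least $1-2\varepsilon$. Stop if they fail. By \eqref{eq:lyap}, the conditional mean of $\cV_{1/16}$ grows by a bounded factor. So the two matrices at size $s_0$ differ by $o(1)$ in probability.

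The differences of the logarithms in \eqref{eq:N} form a martingale. Its variance is at most $C\sum_{s>s_0}s^{-17/16}$ times the largest of these conditional means, so it is also $o(1)$. Finally, $\cN(D_{K_{s_0}}W)$ is continuous in $W$ unless $D_{K_{s_0}}W$ has the eigenvalue $1$. An eigenvalue lies within distance $x$ of $1$ with probability at most $Cs_0x$. Thus $\cN(D_{K_t}W_1)-\cN(D_{K_t}W_2)\to0$ in probability, and the two limit laws coincide. \qed

\section{Applications}\label{sec:app}

Let $\mathcal L$ be the total length of $\Gamma/G$. In this section we assume that
\begin{equation}\label{eq:hyp}
\max|\Sigma_{ee'}|,\ \max\ell/\mathcal L\le\Lambda^{-C_G-1}.
\end{equation}
A shift of the wave number is then the allowed perturbation $\pi y\ell/\mathcal L$. It has $\mathsf m=2\pi|G|y$, and its Green--Kubo norm tends to zero.

The gap is easy to estimate when all entries of $\Sigma_v$ have modulus $(\deg v)^{-1/2}$. Then $\sM=\mathsf P\sJ$, where $\mathsf P$ averages over the edges leaving a vertex. The operator $\mathsf P\sJ\mathsf P$ is the simple random walk on $\Gamma$; let $\lambda_2$ be its second eigenvalue. If $|(1-\sM)f|=x$, then $|(1-\mathsf P)f|\le x$ and $|(\mathsf P-\mathsf P\sJ\mathsf P)f|\le2x$. So $(1-\lambda_2)/4$ is a gap. In particular, \eqref{eq:hyp} holds for expanders of degree at least $(\log N)^C$ with such vertex matrices and with $\max\ell=O(\mathcal L/N)$. This includes Example~\ref{ex:Q8} and the period of Example~\ref{ex:Bloch}.

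\subsection{Parametric correlations and Bloch bands}

\begin{cor}\label{cor:param}
Let $G$ be trivial. Let $\psi_1,\dots,\psi_r$ have mean zero and be orthonormal for the Green--Kubo form. Suppose that each is even or odd under $\sJ$, and that $\max|\psi_j(e)|\le\Lambda^{-C_G-1}$ and $|\psi_j|=o(\Lambda)$. Then the flows of $\pi y\ell/\mathcal L+\sum x_j\psi_j$, as a process indexed by $(x,y)\in\mathbb R^{r+1}$, have the same limiting finite-dimensional distributions as
\[
\flow\Bigl(\frac1n\Bigl(2\pi y+\sum_jx_jH_j\Bigr),\ \mathrm{COE}_n\Bigr).
\]
The $H_j$ are independent standard Gaussian Hermitian matrices with zero diagonal. They are real for even $\psi_j$ and purely imaginary for odd $\psi_j$.
\end{cor}

\begin{proof}
These are the matrices of Definition~\ref{def:model} for this family.
\end{proof}

For even $\psi_j$ this is the parametric universality of \cite{SA}. For odd $\psi_j$ it is the circular form of the crossover of \cite{PM}. It holds jointly in the parameter and in distribution, whereas \cite{GA} considered the two-point function.

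A $\mathbb Z$-periodic graph is described by an odd integer function $\vartheta$ on the edges of its period. Its Bloch operators are the perturbations by multiples of $\vartheta$. The number $\mathsf g=\GK\vartheta\vartheta$ equals $2N$ times the variance per step of the classical displacement, and it is the conductance meant in Example~\ref{ex:Bloch}. There $\mathsf g$ is a positive constant times $N$, so the corollary applies to $\psi=\vartheta/\sqrt{\mathsf g}$. The bands thus move by one spacing on the scale $\mathsf g^{-1/2}$, which is the scaling relation of \cite{ET}. Taking $G$ cyclic treats the neighbourhoods of rational quasi-momenta in the same way.

\subsection{Exact and broken symmetry}

\begin{cor}\label{cor:three}
Assume \eqref{eq:hyp}, and choose one irreducible $\rho$ from each pair $\{\rho,\bar\rho\}$. Centre the spectrum of $\Gamma_\rho$ at $k$ and multiply it by $\mathcal L\deg\rho/\pi$. In the limit of Theorem~\ref{thm:graph}, these spectra converge jointly to independent point processes. The limit is the GOE bulk process for real $\rho$ and the GUE bulk process for complex $\rho$, both of density one. For quaternionic $\rho$ it is the GSE bulk process of density $\frac12$, with every point doubled.

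Here and in Corollary~\ref{cor:param}, all joint moments of the numbers of levels in intervals converge as well.
\end{cor}

\begin{proof}
The covariance vanishes, so the model consists of the rotated eigenphases of independent circular ensembles. These converge to the bulk processes \cite{Me}.

For the moments we adapt the spectral averaging of \cite{CGK}. Let $\mathsf n$ be the flow produced by advancing the phase of each port $j$ by $h_j\ge0$. Advancing one port at a time gives $\mathsf n=\sum\mathsf n_j$ with $\mathsf n_j\ge0$. The mean of $\mathsf n_j$ over $z_j$ is $bh_j/2\pi$. A full turn of one phase produces the flow $b$, so changing $z_j$ changes $\mathsf n$ by at most $b$. Hence
\[
\E\,\mathsf n^{p+1}\le\frac b{2\pi}\Bigl(\sum_jh_j\Bigr)\E(\mathsf n+b)^p ,
\]
and all moments are bounded uniformly in $N$.
\end{proof}

Corollary~\ref{cor:three} is the situation described in \cite{JMS1,JMS2}. Theorem~\ref{thm:graph} also shows how it dissolves. For example, let $G=\{1,g\}$, let $\varphi$ be even under $\sJ$, and suppose that $g\varphi=-\varphi$. The matrix $X_\al$ is then a real Gaussian coupling between two independent orthogonal ensembles, as in \cite{GW}. Its squared Hilbert--Schmidt norm tends to the limit of $\GK\varphi\varphi$. For $G=Q_8$, a function $\varphi$ that is not invariant gives the statement of Example~\ref{ex:Q8}.

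\appendix

\section{Proof of the flatness estimates}\label{app:flat}

We use two inequalities for matrices of size at most $n$.
\begin{itemize}
\item \emph{Freedman} \cite{T1}. Suppose martingale differences $\Theta_j$ have norm at most $h$, and both predictable sums $\sum\E\,\Theta_j\Theta_j^*$ and $\sum\E\,\Theta_j^*\Theta_j$ have norm at most $v$. Then $\|\sum\Theta_j\|\ge x$ with probability at most $2n\exp(-x^2/(2v+2hx/3))$.
\item \emph{Chernoff} \cite{T2}. Suppose independent positive semidefinite matrices have norm at most $h$, and the mean of their sum has norm $v$. For $x\ge ev$, the sum has norm at least $x$ with probability at most $n(ev/x)^{x/h}$.
\end{itemize}
We apply the first with $x=\sqrt v\log N+h\log^2N$. All exceptional events below then have probability $e^{-c\log^2N}$, which absorbs the unions over ports and sizes.

\begin{lem}\label{lem:run}
There is $q=q(b)$ such that the following holds for large $C_0$, and for $N$ large in terms of $H$. Let $S\in\cS_K$ satisfy \textup{(A1)} with $\delta\le\Lambda^{-C_0}$, and let $S_\al$ be unitary with $\delta(S_\al)\le\delta$. With probability at least $1-e^{-c\log^2N}$, all $s\ge\Lambda^{C_0}$ satisfy
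\[
\delta(W_s)\le\Lambda^q(\delta+s^{-1/2}),\qquad\nu(W_s)\le\Lambda^2\sqrt{s/N}+\Lambda^q(\delta+s^{-1/2}).
\]
The first bound also holds for $W_{\al,s}$, provided that $|\Delta_{\al,r}|\le H$ for all $r>s$.
\end{lem}

\begin{proof}
For a unitary $W$, the matrix $m_{ij}=|W_{ij}|^2/b$ is doubly stochastic. Let $\mathcal I(W)$ be the largest sum of the $m_{ij}^2$ over a row or a column. Put $\theta_s=\delta^2+1/s$ and $\epsilon_s=\Lambda^{p+4}\theta_s$, where $p=p(b)$ is chosen in Step~3. Taking $C_0$ large makes $\epsilon_s$ smaller than any prescribed negative power of $\Lambda$. Extend $P_s$ and $R_s$ by zero to the closed ports. We stop when one of the following first fails:
\begin{gather}
\mathcal I(W_s)\le\Lambda^p\theta_s,\qquad\delta(W_s)^2\le\epsilon_s,\label{eq:b1}\\
\|R_s-P_sR_NP_s\|\le\Lambda^4\sqrt{\epsilon_s},\label{eq:b2}\\
\|P_s(R_N-P_N)P_s\|\le C\Lambda(\sqrt{s/N}+\delta).\label{eq:b3}
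\end{gather}
We also require \eqref{eq:b1} for $W_{\al,s}$ while the proviso holds. Since $M-\Pi=(R-P)(1-M)$, we have $\nu(W_s)\le2\|R_s-P_s\|$. So these bounds imply the lemma, and they give $\|R_s\|\le\Lambda$. We show that each is unlikely to fail.

\emph{Step 1: \eqref{eq:b3}.} The operator $R_N-P_N=M_NR_N$ has norm at most $1/\gamma$. Its block rows $h_i$ have norm at most $C\delta/\gamma$. The square of the left side of \eqref{eq:b3} is at most $\|\sum_{i\in K_s}h_i^*h_i\|$. If each port is kept independently with probability $\min(1,2s/N)$, then with probability at least $\frac12$ the sample contains a uniform $s$-element subset. The Chernoff inequality therefore bounds the sum by $C\gamma^{-2}(s/N+\delta^2\log^2N)$.

\emph{Step 2: the entries.} While $i$ and $j$ are open, $W_{ij}$ is a martingale. At size $r$ its increment $W_{il}ZW_{lj}$ has norm at most $2\epsilon_r$. Its variance is at most $Cr^{-1}\sum_lm_{il}m_{lj}\le C\Lambda^p\theta_r/r$. Freedman's inequality gives, at size $s$,
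\[
\|W_{ij}\|\le\delta+C(\Lambda^p\theta_s)^{1/2}\log^{3/2}N+C\epsilon_s\log^2N<\sqrt{\epsilon_s}.
\]

\emph{Step 3: the rows.} Let $\mathcal I_i=\sum_jm_{ij}^2$; columns are treated in the same way. Expanding fourth powers shows that $\mathcal I_i'-\mathcal I_i\le\xi$ for $l\ne i$, where
\[
\xi=-m_{il}^2+\frac4b\Re\sum_{j\ne l}m_{ij}\tr(W_{ij}^*W_{il}ZW_{lj})+Cm_{il}\sum_jm_{ij}m_{lj}+C\epsilon_rm_{il}^2 .
\]
By unitarity, $\sum_l|\sum_jm_{ij}W_{lj}W_{ij}^*|^2=b\sum_jm_{ij}^3\le C\epsilon_r^2$. It follows that $\sum_l\max_z\xi^2\le C\epsilon_r^3$. The second term of $\xi$ has mean zero. Let $\nu_0$ be the norm of $m$ on vectors of mean zero. Then
\[
\E_r\xi\le r^{-1}(-1+C\nu_0+C\epsilon_r)\,\mathcal I_i+Cr^{-2}.
\]
For $W_r$, the matrix $m$ is the compression of $M$ to scalar functions, so $\nu_0\le\nu(W_r)$. For $W_{\al,r}$, comparing entries gives $\nu_0\le\nu(W_r)+CH\sqrt{\epsilon_r}$. So the bracket is always at most some $C_1=C_1(b)$, and it is negative for $r\le N/\Lambda^5$. Iterate, and apply Freedman's inequality with the resulting deterministic weights. At size $s$ this gives
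\[
\mathcal I_i\le C\Lambda^{5C_1}\bigl(\delta^2+1/s+\epsilon_s^{3/2}\log^2N\bigr)<\Lambda^p\theta_s,\qquad p=5C_1+1 .
\]

\emph{Step 4: \eqref{eq:b2}.} Since $\E_zZXZ^*=(1-M_{ll})^{-1}X$, the operator $1-\E_zM'$ is the Schur complement of $1-M$. Eliminating $l$ from $(1-M)Rf=f$ shows that its inverse on $\ran P'$ is $\bar R=P'RP'$.

Put $\Xi=M'-\E_zM'$, so that $\Xi=P'\Xi P'$. Then $(\Xi f)_i$ is the sum of $W_{il}Z\sum_jW_{lj}f_jW_{ij}^*$, a term of the adjoint form, and a term of size $Cm_{il}\sum_jm_{lj}|f_j|$. Unitarity gives $|\Xi f|^2\le C\epsilon_r\sum_jm_{lj}|f_j|^2$. Therefore
\[
\|\Xi\|\le C\epsilon_r,\qquad\sum_l\max_z|\Xi f|^2\le C\epsilon_r|f|^2,
\]
and the same holds for $\Xi^*$. We have $\Xi\bar Rf=\Xi Rf-\Xi R(P-P')f$ and $|(P-P')f|\le2|(Pf)_l|$. So $\E_r|\Xi\bar Rf|^2\le C\Lambda^2\epsilon_r|f|^2/r$, and likewise for the adjoints.

The inverse $R'$ exists because $\|\bar R\|\|\Xi\|\le\frac12$. The difference $\Theta=R'-\bar R$ satisfies
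\[
\Theta=R'\Xi\bar R=\bar R\Xi R'=\bar R\Xi\bar R+\bar R\Xi R'\Xi\bar R ,
\]
and $\E_z\bar R\Xi\bar R=0$. Hence
\[
\|\Theta\|\le C\Lambda^2\epsilon_r,\quad\|\E_r\Theta\|\le\frac{C\Lambda^3\epsilon_r}r,\quad
\|\E_r\Theta^*\Theta\|+\|\E_r\Theta\Theta^*\|\le\frac{C\Lambda^4\epsilon_r}r .
\]
The ranges of the $P_r$ are nested, so $R_s-P_sR_NP_s=P_s(\sum_{r>s}\Theta_r)P_s$. Freedman's inequality gives \eqref{eq:b2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Apply the lemma with $2\delta$ in place of $\delta$. This gives (a) and (c) for $s\ge s_*$. For $s_*<n\le s_*^4$, it also gives $\delta(W_n)\le n^{-1/8}$ and $\nu(W_n)\le\frac12$.

Whenever these two bounds hold at a large size $n=s^4$, restart the lemma from $W_n$ with $\gamma=\frac12$ and $\delta=n^{-1/8}$. Outside an event of conditional probability $e^{-c\log^2s}$, we get $\delta(W_s),\nu(W_s)\le s^{-1/2}\log^{q+1}s$. This is enough to restart at $s$. The matrices $W_\al$ are carried along while the proviso holds.

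For $t\le s\le s_*$, one of $s^4,s^{16},\dots$ lies in $(s_*,s_*^4]$, and we descend from it to $s$. Summing the exceptional probabilities and renaming $q$ finishes the proof.
\end{proof}

\section{Gaussian amplitudes}\label{app:gauss}

In this appendix $N$ is large in terms of all sizes mentioned. We call a size $s$ \emph{good} if Proposition~\ref{prop:flat}(b) holds at $s$, and we put $\eta=\eta_s=s^{-1/2}\log^qs$. We first prove a central limit theorem at a large size $T$. We then show that its error grows only by an arbitrarily small power of $T$ on the way down to a fixed size.

\subsection{A central limit theorem for the entries}

Let $y$ be the Gaussian element of the commutant of $G$ in $\End V$ defined as follows. Its quotient by $\rho$, of size $b_\rho$, has independent circular complex entries of variance $1/b_\rho$, and different quotients are independent. Thus $\E\,yXy^*=\varpi(X)$ and $\E\,y\otimes y=0$.

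\begin{lem}\label{lem:clt}
Choose a fixed number of distinct ports uniformly from $K_T$. Take one block $\sqrt T\,(W_T)_{ij}$ for each unordered pair of them. Each joint moment of these blocks is within $O(T^{-1/3})$ of the same moment for independent copies of $y$.
\end{lem}

\begin{proof}
Condition on the chosen ports, and let $x_s$ be the tuple of their blocks in $W_s$. The next port is uniform among the other open ports. At a good size, the increments $W_{il}ZW_{lj}$ are $O(\eta^2)$, with zero mean and zero pseudo-covariance. The covariance of the increments for $(i,j)$ and $(i',j')$ is the map
\[
X\mapsto\frac1s\Bigl(\sum_{l\in K_s}W_{il}W_{lj}XW_{lj'}^*W_{i'l}^*+O(s\eta^6)\Bigr).
\]
For equal pairs, the sum is $\varpi(X)/s+((M-\Pi)^2)_{ij}X$. The last term has mean square $O(\eta^4/s)$ over the chosen ports. For different pairs, one of $i,j$ lies outside $\{i',j'\}$. Averaging over that port and using unitarity shows that the sum has mean square $O(\eta^6)$. So the covariance is $s^{-2}$ times that of a tuple $\mathbf y$ of independent copies of $y$, with a mean error $O(\eta^3/s)$.

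For a polynomial $\Phi$, put $\Phi_s(x)=\E\,\Phi(\sqrt T\,x+\sqrt{1-T/s}\;\mathbf y)$ for $T\le s\le T^2$. Then $\Phi_s(x)=\E\,\Phi_{s-1}(x+\mathbf y/\sqrt{s(s-1)})$. Taylor's formula gives
\[
|\E\,\Phi_{s-1}(x_{s-1})-\E\,\Phi_s(x_s)|\le(Ts^{-5/2}+T^{3/2}s^{-3})\log^CT,
\]
up to the contribution of sizes that are not good, which is smaller than any power of $1/T$. Also $\E\,\Phi_{T^2}(x_{T^2})=\E\,\Phi(\mathbf y)+O(T^{-1/2}\log^CT)$. Summing over $s$ proves the lemma.
\end{proof}

\subsection{Propagation of tensors}

For $W\in\cS_K$, let $\mathcal T_W=\{x\in V^K:W\bar x=x\}$. Since $\check L=L^T$, equation \eqref{eq:lift} reads $LW=W'\bar L$. So $L$ maps $\mathcal T_W$ into $\mathcal T_{W'}$. Since $LWe_l=\bar zLe_l$, the columns of $\bar\omega_lLe_l$ also lie in $\mathcal T_{W'}$.

Regard $V$ as a real space, and let $X\in\mathcal T_W^{\otimes n}$ be a real tensor with blocks $X(k)$, $k\in K^n$. For a partition $\pi$ of $\{1,\dots,n\}$ into $|\pi|$ parts, let $D_\pi=\sum|X(k)|^2$, the sum being over all $k$ that are constant on the parts. Fix $0<\varepsilon<1$ and put
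\[
\|X\|_s^2=\sum_\pi\lambda^{n-|\pi|}D_\pi,\qquad\lambda=s^{1-\varepsilon}.
\]

\begin{lem}\label{lem:tensor}
At a good size $s\ge s_0(n,\varepsilon)$, we have $\E_s\|L^{\otimes n}X\|_{s-1}^2\le(1+n\varepsilon/s)\|X\|_s^2$.
\end{lem}

\begin{proof}
Fix $\pi$, with $n_1$ singleton parts and $n_2$ larger parts. All $k$ below are constant on its parts. Call a quantity \emph{negligible} if it is $o(\lambda^{|\pi|-n}\|X\|_s^2)$. For instance, $D_{\pi'}$ is negligible when $|\pi'|<|\pi|$.

For $k$ avoiding $l$, we have $(L^{\otimes n}X)(k)=\sum_{A\subset\{1,\dots,n\}}X_A^l(k)$. Here $X_A^l(k)$ is obtained by replacing $k_j$ with $l$ and applying $W_{k_jl}Z$ in each slot $j\in A$. Set $X_A^l(k)=0$ if $k$ contains $l$. We expand the square, average over $z$, and sum over $k$ and $l$.

\emph{The empty set.} Its square contributes at most $(s-|\pi|)D_\pi$ plus a negligible term.

\emph{Squares of the other terms.} Suppose that $A\ne\emptyset$ contains exactly $f$ whole parts of $\pi$. Let $\pi_A$ consist of $A$ and the nonempty remainders of the parts of $\pi$. Then $|\pi_A|=|\pi|-f+1$. Use $\sum_kW_{kl}^*W_{kl}=1$ in one slot of each of the $f$ parts, and the bound $\eta$ in the other slots of $A$. This gives
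\begin{equation}\label{eq:sq}
\sum_{l,k}|X_A^l(k)|^2\le(1+C\eta)\,\eta^{2(|A|-f)}D_{\pi_A}.
\end{equation}
The right side is negligible when $\eta^{2(|A|-f)}\lambda^{1-f}\to0$. This holds unless $A$ is a singleton part. The singleton parts contribute at most $(n_1+o(1))D_\pi$.

\emph{Cross terms of two nonempty sets.} By the Cauchy--Schwarz inequality, only pairs of distinct singleton parts need attention. Move each factor $W_{kl}Z$ to the other side of the inner product. For $x\in\mathcal T_W$ we have $\sum_{k\ne l}W_{kl}^*x_k=\bar x_l-W_{ll}^*x_l$. So both tensors now have the index $l$ in both slots. The cross term is at most $CD_{\pi'}$, where $\pi'$ merges the two singletons, and it is negligible.

\emph{Cross terms with the empty set.} These are at most $2D_\pi^{1/2}|\sum_l\E_zX_A^l|$, and they vanish for $|A|=1$. Let $|A|\ge2$. If $f=0$, then \eqref{eq:sq} gives $|\sum_lX_A^l|^2\le Cs\eta^4D_{\pi_A}$. This is negligible because $s\eta^4\lambda\to0$.

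If $A$ contains a part of size $r$, consider the block matrix $(W_{kl}^{\otimes r})_{k,l}$. It is a compression of $W^{\otimes r}$, so it has norm at most $1+\eta$ after its diagonal is removed. Treating the other slots as in \eqref{eq:sq} gives
\[
\Bigl|\sum_lX_A^l\Bigr|^2\le(1+C\eta)\,\eta^{2(|A|-r-f+1)}D_{\pi_A}.
\]
This is negligible unless $A$ equals that part. So these cross terms contribute at most $(2n_2+o(1))D_\pi$ plus a negligible term.

Altogether, $s\,\E_sD_\pi'\le(s+n_2)D_\pi$ up to negligible terms, and $n_2\le n-|\pi|$. In passing from $s$ to $s-1$, the weight of $D_\pi$ is multiplied by $1-(1-\varepsilon)(n-|\pi|)/s+O(s^{-2})$. The net growth factor is at most $1+(\varepsilon(n-1)+o(1))/s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gauss}}

For a closed port $j$, let $v_j^{(s)}:V\to V^{K_s}$ be $\bar\omega_j$ times the $j$-th block column of the product of the matrices $L$ from size $N$ to size $s$. It does not depend on the order of closing, and its columns lie in $\mathcal T_{W_s}$. The matrix $v$ in \eqref{eq:v} is $(v_j^{(t)})_{j\in J}$.

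Let $T$ be large. Take a column $\mathbf y=(y_k)_{k\in K_T}$ of independent copies of $y$, independent of everything else, and put
\[
\tilde v=(2T)^{-1/2}(\mathbf y+W_T\bar{\mathbf y}).
\]
Its columns lie in $\mathcal T_{W_T}$. The blocks of $\sqrt T\,\tilde v$ have the covariance of independent copies of $y$, and their pseudo-covariance is $O(\eta_T)$ when $T$ is good. The law of a row of $m$ independent copies of $\tilde v$ is invariant under right multiplication by $\cO_m$.

Choose any $n$ column indices of $V$, and use them to form the real tensor
\[
X=\frac1T\sum_{j\in K_{2T}\setminus K_T}(v_j^{(T)})^{\otimes n}-\E_{\mathbf y}\,\tilde v^{\otimes n}.
\]
We omit from the sum every $j$ for which $v_j^{(T)}$ has a block of norm above $2\eta_T$.

By exchangeability, any two ports $j\ne j'$ in the sum may be taken to be the last two closed. If $T+2$ is good, then $(v_j^{(T)})_k=\omega_j(W_{T+2})_{kj}+O(\eta_T^2)$. So a given $j$ is omitted with probability at most $Ce^{-c\log^2T}$. Expand $|X(k)|^2$ as a sum over $j$ and $j'$, and apply Lemma~\ref{lem:clt}. The phases $\omega_j$ do not matter, since $y$ is circular. For $k$ uniform with any prescribed pattern of coincidences, we obtain $\E|X(k)|^2\le CT^{-n-1/3}$. Hence $\E\|X\|_T^2\le CT^{-1/3}$.

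Let $\mathcal E$ be the event that all sizes in $(t,T]$ are good. Its complement has probability at most $Ce^{-c\log^2t}$. Apply Lemma~\ref{lem:tensor} with $\varepsilon=1/(4n)$, and use the boundedness of $L$ for the finitely many steps below $s_0$. The image $X_t$ of $X$ at size $t$ satisfies
\[
\E\,|X_t|^21_{\mathcal E}\le C_nT^{1/4-1/3}\longrightarrow0 .
\]

Condition on the order and on all phases. The image of $\tilde v$ at size $t$ is then Gaussian. Its covariance is tight on $\mathcal E$, because $\E_z|Lx|^2=|x|^2$ by \eqref{eq:LL}. We have shown that, on $\mathcal E$, each moment of the empirical law of $(v_j^{(t)})_{j\in K_{2T}\setminus K_T}$, with the omitted terms set to zero, approaches the corresponding moment of this Gaussian in probability. Gaussian laws are determined by their moments, and the omitted fraction tends to zero. So the bounded Lipschitz distance between the empirical law and the Gaussian law tends to zero in probability on $\mathcal E$.

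Finally, choose $m$ distinct ports uniformly from $K_{2T}\setminus K_T$. By exchangeability, their amplitudes have the same joint law with $(W_t,(Y_{\al,t})_\al,D_K)$ as $v$ has. Conditionally on the order and the phases, they are asymptotically $m$ independent samples of the Gaussian law, on $\mathcal E$. The law of such a sample is invariant under $\cO_m$. So replacing $v$ by $vO$ changes the mean of a bounded Lipschitz function $\Phi$ by at most $Ce^{-c\log^2t}\sup|\Phi|+o(1)$. Letting $N\to\infty$ and then $T\to\infty$ proves the proposition. \qed

\end{document}
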